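\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Col}{\operatorname{col}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{The exact bound in the quadratic Littlewood--Offord problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Let $Q$ be a quadratic polynomial in independent Rademacher variables, and suppose that $Q$ cannot be forced to vanish by fixing fewer than $m$ of them. How likely can it be that $Q=0$? Kwan and Sauermann showed that the answer has order $1/\sqrt m$, and asked about the constant. We determine the maximum exactly for all sufficiently large $m$. It is asymptotic to $\sqrt{8/(\pi m)}$. The natural candidate, which vanishes on the two middle layers of a cube, is optimal for even $m$ but not for odd $m$.

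The proof rests on an inverse theorem for quadratic polynomials with a point probability of order $1/\sqrt m$, and on an analogue of Edwards' bound for maximum cuts. We also find, for all $n$ and $d$, the maximum number of isolated zeros of a degree-$d$ polynomial on $\{-1,1\}^n$.
\end{abstract}

\section{Introduction}

Let $\xi=(\xi_1,\dots,\xi_n)$ be uniformly distributed on $\{-1,1\}^n$. The \emph{polynomial Littlewood--Offord problem} asks how large $\Pr[P(\xi)=z]$ can be for a low-degree polynomial $P$ that depends substantially on many variables. In the linear case the answer is known exactly. Improving on Littlewood and Offord~\cite{LO}, Erd\H os~\cite{Erd} proved that a linear form with $m$ nonzero coefficients takes each value with probability at most
\[
\rho(m):=2^{-m}\binom{m}{\lfloor m/2\rfloor}=(1+o(1))\sqrt{\frac{2}{\pi m}},
\]
and this is attained when the coefficients are equal.

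The quadratic case was popularised by Costello, Tao and Vu~\cite{CTV}. Costello~\cite{Cos} obtained the correct exponent, and Meka, Nguyen and Vu~\cite{MNV} came within a polylogarithmic factor of the truth using a theorem of Kane~\cite{Kan}. Kwan and Sauermann~\cite{KS} then proved the bound $O(1/\sqrt m)$ for every quadratic polynomial whose value cannot be determined by fixing fewer than $m$ variables. Recently, Grebennikov~\cite{Gre} presented an argument, found by GPT-6 Pro, which gives $O(2^dd/\sqrt m)$ in every degree $d$. As he explains, such a bound also follows from OpenAI's proof of the asymptotic Gotsman--Linial conjecture~\cite{OAI}.

These results settle the order of magnitude. They leave open the optimal constant in the quadratic case, a question raised in \cite[Remark~1.4]{KS}. In this paper we answer it for large $m$, with a bound that is exact in the same sense as Erd\H os's.

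Call a polynomial \emph{$m$-robust} if its zero set in $\{-1,1\}^n$ contains no subcube of codimension less than $m$. Define
\[
\mu(m)=\begin{cases}\bigl(2-\frac{2}{m+2}\bigr)\rho(m)&\text{if $m$ is even},\\[3pt] \bigl(2-\frac1m\bigr)\rho(m)&\text{if $m$ is odd}.\end{cases}
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $m_0$ such that for all $m\ge m_0$ and all $n$, every $m$-robust polynomial $Q\in\RR[x_1,\dots,x_n]$ of degree at most $2$ satisfies
\[
\Pr[Q(\xi)=0]\le\mu(m).
\]
Equality is attained by
\begin{align*}
&(x_1+\dots+x_{m+1})^2-1&&\text{if $m$ is even},\\
&(x_1+\dots+x_{m-1}+x_m+x_{m+1})(x_1+\dots+x_{m-1}-2x_m)&&\text{if $m$ is odd}.
\end{align*}
\end{theorem}

\begin{remark}
The hypothesis of \cite[Theorem~1.1]{KS} says that $Q-z$ is $m$-robust for every $z$. Our weaker hypothesis is the one used in \cite{Gre,GK}. The two examples satisfy the stronger one, so $\mu(m)$ is also the exact maximum of $\sup_z\Pr[Q(\xi)=z]$ in the setting of \cite{KS}. By Stirling's formula,
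\begin{equation}\label{eq:mu}
\mu(m)=\sqrt{\frac{8}{\pi m}}\Bigl(1-\frac5{4m}+O(m^{-2})\Bigr),
\end{equation}
so the best constant for large $m$ is $\sqrt{8/\pi}$. Grebennikov and Kwan~\cite[Theorem~1.6]{GK} found the same constant in a related problem about sets in convex position in bounded dimension.
\end{remark}

\begin{remark}
Kwan and Sauermann suggested polynomials vanishing on two middle layers as candidates for the worst case. They also warned that this guess might fail, as the precise Gotsman--Linial conjecture does~\cite{Cha}. With $m+1$ variables their candidate is $m$-robust and vanishes with probability $2\rho(m+2)$. This equals $\mu(m)$ for even $m$, but is smaller for odd $m\ge5$. For example, when $m=5$ it has $35$ zeros in $\{-1,1\}^6$, while the polynomial in Theorem~\ref{thm:main} has $36$.
\end{remark}

A main step is to describe the polynomials that come within any constant factor of the maximum. The \emph{graph} of a quadratic polynomial $Q$ joins distinct $i,j$ when the coefficient of $x_ix_j$ is nonzero. Say that $Q$ \emph{splits outside} a set $X$ of variables if there are linear forms $L,L'$ such that every edge in the graph of $Q-LL'$ meets $X$.

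\begin{theorem}\label{thm:inverse}
For every $\eps>0$ there is $D$ such that the following holds for all sufficiently large $m$. If $Q$ is an $m$-robust quadratic polynomial with $\Pr[Q(\xi)=0]\ge\eps/\sqrt m$, then there is a set $X$ of at most $\eps m$ variables such that
\begin{itemize}
\item[(a)] deleting $X$ from the graph of $Q$ leaves maximum degree at most $D$, or
\item[(b)] $Q$ splits outside $X$.
\end{itemize}
\end{theorem}

Both alternatives are needed, as $x_1x_2+x_3x_4+\cdots$ and $(x_1+x_2+\cdots)^2$ show. The inverse theorems in \cite{Cos,GK,JKSW} save a power of $m$, but they concern dense polynomials or polynomials of bounded rank. Theorem~\ref{thm:inverse} saves only an arbitrary constant factor, and makes neither assumption.

\subsection{Isolated zeros in arbitrary degree}

A zero of a polynomial on $\{-1,1\}^n$ is \emph{isolated} if none of its $n$ neighbours is a zero. Thus an $n$-variable polynomial is $n$-robust exactly when all its zeros are isolated. Here one of our tools gives an exact result with no restriction on the parameters. The case $d=1$ is Erd\H os's theorem.

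\begin{theorem}\label{thm:isolated}
For all $n,d\ge1$, the maximum number of isolated zeros in $\{-1,1\}^n$ of a real polynomial of degree at most $d$ is the sum of the $2d$ largest terms of the sequence $\bigl(\binom{n-1}{i}\bigr)_{i\in\ZZ}$.
\end{theorem}

\textit{Notation.} We identify polynomials with functions on the cube and write them multilinearly. \emph{Quadratic} and \emph{affine} mean degree at most $2$ and at most $1$. We abbreviate $\Pr[Q(\xi)=0]$ to $\Pr[Q=0]$, and put $p_N(t)=\Pr[\xi_1+\dots+\xi_N=t]$. Two facts are used throughout. Fixing $j$ variables of an $m$-robust polynomial leaves an $(m-j)$-robust polynomial. An $m$-robust polynomial that has a zero involves at least $m$ variables. Numbered references to \cite{KS} follow its first arXiv version.

\section{Key ideas, in comparison with previous work}

\subsection{Ranks and resampling}
The argument in \cite{Gre} studies the projection onto polynomials of degree at most $k$. It shows that this projection commutes, up to an error of low rank, with multiplication by the indicator of a low-degree zero set. It then sums over $k$ to bound a total influence. We use the same low-rank phenomenon (Lemma~\ref{lem:rank}), but for a single $k$. Taking $k=(n-1)/2$ gives Theorem~\ref{thm:isolated}.

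Taking $k$ several standard deviations below the middle gives a variant of decoupling (Lemma~\ref{lem:resample}). It bounds $\Pr[Q=0]$ in terms of the probability that a zero survives the resampling of boundedly many variables. If $\Pr[Q=0]$ has order $1/\sqrt m$, it follows that resampling a bounded set outside a small exceptional set preserves the value of $Q$ about as often as it would for a one-dimensional random walk. Theorem~\ref{thm:inverse} then follows from Hal\'asz's inequality and some linear algebra.

\subsection{From structure to an exact bound}
In alternative (a) of Theorem~\ref{thm:inverse}, Fourier analysis gives a bound of $1.83\rho(m)$, well below $\mu(m)$ (Section~\ref{sec:sparse}). In alternative (b), a nearly extremal $Q$ is either a product of two affine functions, or the square of an affine function minus a polynomial in few variables (Section~\ref{sec:structure}). Products are treated directly in Section~\ref{sec:products}.

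In the other case, we apply the structural result again at a smaller scale to reduce to boundedly many exceptional variables. Their effect is a relative correction of order $1/m$, governed by the mean of a quadratic polynomial whose values are perfect squares. In Section~\ref{sec:edwards} we bound this mean from below and analyse equality. We use the matching argument familiar from Edwards-type bounds for maximum cuts~\cite{Edw}.

\section{Preliminaries}

For $t\equiv N\pmod 2$, the identity $p_N(t+2)/p_N(t)=(N-t)/(N+t+2)$ gives
\begin{equation}\label{eq:binom}
\rho(N)\Bigl(1-\frac{t^2}{2N}\Bigr)\le p_N(t)\le\rho(N)\exp\Bigl(-\frac{t^2-1}{4N}\Bigr).
\end{equation}
If moreover $t$ and $N-m$ are bounded, then Stirling's formula gives
\begin{equation}\label{eq:stirling}
p_N(t)=\sqrt{\frac2{\pi m}}\Bigl(1-\frac{N-m+t^2+1/2}{2m}+O(m^{-2})\Bigr).
\end{equation}
For $m\ge2$ put $\rho'(m)=p_{2\lfloor m/2\rfloor}(2)$. By Pascal's rule, $2^m\rho'(m)$ is the sum of the four largest binomial coefficients $\binom{m-2}{i}$. Both $\rho$ and $\rho'$ are nonincreasing, $\rho(2k-1)=\rho(2k)$, and direct calculation shows that
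\begin{equation}\label{eq:murho}
\mu(m)=\rho(m)+\rho'(m)\ge2\rho(m+2),
\end{equation}
with equality in the last step for even $m$.

\begin{lemma}\label{lem:linear}
Let $L$ be a linear form with $n$ nonzero coefficients, and let $t\in\RR$.
\begin{itemize}
\item[(i)] If these coefficients include $b$ disjoint pairs, each with unequal absolute values, then $\Pr[L=t]\le\rho(n+b)$.
\item[(ii)] If $n\ge m\ge2$ and $\Pr[L=t]>\rho'(m)$, then after rescaling, all nonzero coefficients are $\pm1$ and $|t|\le1$.
\end{itemize}
\end{lemma}
\begin{proof}
Each pair contributes one of four distinct, equally likely values. So $\{L=t\}$ is an antichain in a product of $b$ chains of size $4$ and $n-2b$ chains of size $2$. In a product of chains, a middle level is a largest antichain~\cite{BTK}. Hence $\Pr[L=t]$ is at most the central point probability of a sum of $n-2b$ signs and $b$ uniform elements of $\{\pm1,\pm3\}$, all independent.

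Replacing one of these $b$ summands by a sum of three signs moves mass from $\pm3$ to $\pm1$. The sum of the other terms is symmetric and unimodal, so the central probability does not decrease. Repeating this proves (i).

For $b=1$, the central probability before any replacement is $\rho'(n)$. Also $p_n(t)\le\rho'(n)$ whenever $|t|\ge2$. This proves (ii).
\end{proof}

We next record the results that we quote. The first is Hal\'asz's inequality~\cite{Hal}, in the form due to Ferber, Jain and Zhao. It follows from \cite[Theorem~3.3]{KS} by a generic projection to $\RR^2$.

\begin{theorem}\label{thm:halasz}
If the real vectors $a_1,\dots,a_n$ include $t$ disjoint linearly independent pairs, then $\Pr[\sum_i\xi_ia_i=v]\le1/t$ for every $v$.
\end{theorem}

\begin{theorem}[Kwan--Sauermann]\label{thm:KS}
Let $Q$ be quadratic.
\begin{itemize}
\item[(i)] If $Q$ is $m$-robust, then $\Pr[Q=0]=O(m^{-1/2})$.
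\item[(ii)] Suppose that $Q$ does not split outside any set of at most $s$ variables, and that $\Lambda$ is an affine function involving more than $s$ variables. Then $\Pr[Q=\Lambda=0]=O(s^{-3/4})$.
\end{itemize}
\end{theorem}
\begin{proof}[Derivation from \cite{KS}]
For (i), apply \cite[Theorem~1.1]{KS}, unless $Q$ can be made constant by fixing fewer than $m/2$ variables. In that case every assignment to those variables leaves an $\lceil m/2\rceil$-robust affine function, and Erd\H os's theorem applies.

For (ii), recall the function $f(k,s)$ from \cite[Definition~5.4]{KS}. It is the supremum of $\Pr[Q=0,\ M\xi=w]$ under two conditions. First, the $k\times n$ matrix $M$ has rank $k$ after deleting any $s$ columns. Second, if $A$ is the symmetric matrix of the quadratic part of $Q$, then no matrix $A+RM+M^{\mathsf T}R'$ has a diagonal principal submatrix of order at least $n-s$. Let $M$ be the coefficient row of $\Lambda$. If the second condition failed, then $Q$ would split outside a set of size at most $s$. So our probability is at most $f(1,s)$. With $s_*=s/3^{500}$, \cite[Theorem~5.5 and Corollary~3.5]{KS} give
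\[
f(1,s)\le\max\bigl\{s_*^{-1},\ s_*^{-3/2}+s_*^{-1/4}f(2,s_*)^{1/2}\bigr\},\qquad f(2,s_*)\le2/s_*.\qedhere
\]
\end{proof}

A \emph{basis} for linear forms $L_1,\dots,L_r$ is a set of $r$ variables on which their coefficient matrix is nonsingular. If there are at most $t$ disjoint bases, then the forms become linearly dependent after deleting at most $rt$ variables. The following is the case of quadric hypersurfaces in \cite[Theorem~1.4]{GK}.

\begin{theorem}[Grebennikov--Kwan]\label{thm:GK}
Let $r\le3$, and let $P(y_1,\dots,y_r)$ have degree $2$ and be irreducible over $\mathbb C$. If $L_1,\dots,L_r$ have $t\ge2$ disjoint bases, then $\Pr[P(L_1,\dots,L_r)=0]=O(t^{-3/4}(\log t)^{C})$, where all constants are absolute.
\end{theorem}

\section{A rank bound and a resampling inequality}

Let $V_k$ be the space of functions of degree at most $k$ on $\{-1,1\}^n$, and let $\Pi$ be the orthogonal projection onto it. For a subset $Y$ of the cube, let $P_Y$ denote multiplication by its indicator. The next lemma is a version of the rank estimate in \cite[Section~2]{Gre}.

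\begin{lemma}\label{lem:rank}
Let $f$ have degree at most $d$, with zero set $Z$, and let $S$ be the complement of $Z$. Then $P_Z\Pi P_S$ and its transpose have rank at most $\sum_{j=k-d+1}^k\binom nj$.
\end{lemma}
\begin{proof}
Restrict $P_Z\Pi$ to the functions supported on $S$. Its kernel contains the orthogonal complement of $P_SV_k$. It also contains $fV_{k-d}$, which lies in $P_SV_k$ and has the same dimension as $P_SV_{k-d}$. So the rank is at most $\dim P_SV_k-\dim P_SV_{k-d}\le\dim V_k-\dim V_{k-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isolated}]
First let $n=2k+1$. The adjacency operator $A$ of the cube acts on monomials of degree $j$ as multiplication by $n-2j$. So it commutes with $\Pi$, is positive definite on $V_k$, and is negative definite on $V_k^\perp$.

Let $g$ be supported on the isolated zeros, and suppose that $P_S\Pi g=0$. Since $Ag$ is supported on $S$, we have $\langle Ag,\Pi g\rangle=0$, which forces $\Pi g=0$. Also $\langle Ag,g\rangle=0$, which now forces $g=0$. By Lemma~\ref{lem:rank}, there are at most $\sum_{j=k-d+1}^k\binom nj$ isolated zeros. For $n=2k+2$, fixing one variable gives the bound $2\sum_{j=k-d+1}^k\binom{n-1}j$. Both expressions equal the sum in the theorem.

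Conversely, a product of $d$ affine functions can vanish on exactly the layers $j,j+2,\dots,j+2d-2$. These zeros are isolated, and their number is $\sum_{i=j-1}^{j+2d-2}\binom{n-1}i$. Choose $j$ to maximise this sum.
\end{proof}

\begin{lemma}\label{lem:resample}
For every $\varphi\in(0,1/4)$ there are $J$ and $N_0$ with the following property. Let $Q$ be quadratic, and let $B_1,\dots,B_N$ be disjoint sets of variables, where $N\ge N_0$. For $T\subseteq\{1,\dots,N\}$, obtain $\xi^T$ from $\xi$ by independently resampling the variables in $\bigcup_{b\in T}B_b$. Then, with an absolute implied constant,
\[
\Pr[Q=0]\le O\Bigl(\frac{\varphi\sqrt{\log(1/\varphi)}}{\sqrt N}\Bigr)+\frac4\varphi\max_{1\le|T|\le J}\Pr[Q(\xi)=Q(\xi^T)=0].
\]
\end{lemma}
\begin{proof}
\textbf{Step 1: An inequality on $\{-1,1\}^N$.} Take $k$ maximal such that $\Phi:=2^{-N}\dim V_k\le\varphi$. For large $N$, the de Moivre--Laplace theorem and the usual Gaussian tail estimates give
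\[
\Phi\ge\varphi/2,\qquad \kappa:=2^{-N}\Bigl(\tbinom Nk+\tbinom N{k-1}\Bigr)=O\bigl(\varphi\sqrt{\log(1/\varphi)/N}\bigr).
\]
The entry of $\Pi$ at two points that differ exactly on $T$ is $\pi_T=2^{-N}\sum_{|I|\le k}(-1)^{|I\cap T|}$. These numbers are the Fourier coefficients of the indicator of a Hamming ball, so $\pi_\emptyset=\sum_T\pi_T^2=\Phi$. The Fourier weight of any halfspace above degree $J$ is $O(J^{-1/2})$, by Peres's theorem (see \cite[Section~5.5]{OD}). Choose $J$ so that $\sum_{|T|>J}\pi_T^2\le\varphi^2/8\le\Phi^2/2$.

Let $Z\subseteq\{-1,1\}^N$ be the zero set of a quadratic polynomial, and let $\delta$ be its density. Let $r_T$ be the probability that a uniform point lies in $Z$ both before and after flipping $T$. The operator $H=P_Z\Pi P_Z$ has eigenvalues in $[0,1]$. Since $H-H^2=P_Z\Pi P_S\Pi P_Z$, Lemma~\ref{lem:rank} shows that at most $\kappa2^N$ of them lie in $(0,1)$. Also
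\[
2^{-N}\tr H=\delta\Phi,\qquad 2^{-N}\tr H^2=\delta\Phi^2+\sum_{T\ne\emptyset}\pi_T^2r_T.
\]
Every $\lambda\in[0,1]$ satisfies $\lambda\le2\Phi\mathbf 1_{0<\lambda<1}+\lambda^2/(2\Phi)$. Summing over the eigenvalues gives $\delta\le4\kappa+\Phi^{-2}\sum_{T\ne\emptyset}\pi_T^2r_T$. Using $r_T\le\delta$ for $|T|>J$, we obtain
\begin{equation}\label{eq:cube}
\delta\le8\kappa+2\Phi^{-2}\sum_{1\le|T|\le J}\pi_T^2r_T.
\end{equation}

\step{Step 2: Passing to blocks.} Choose two independent uniform assignments for each block, and one for the variables outside the blocks. Let $\sigma\in\{-1,1\}^N$ select one assignment for each block. Then $Q$ becomes a quadratic polynomial in $\sigma$, and flipping $\sigma_b$ resamples $B_b$. Average \eqref{eq:cube} over the assignments, and use $\sum_T\pi_T^2=\Phi\ge\varphi/2$.
\end{proof}

\section{Proof of the inverse theorem}

For a set $B$ of variables, let $\Col(B)=\Pr[Q(\xi)=Q(\xi')]$, where $\xi'$ is obtained from $\xi$ by resampling $B$. This equals $\sum_z\EE\bigl[\Pr[Q=z\mid(\xi_i)_{i\notin B}]^2\bigr]$. By Jensen's inequality, it does not increase when $B$ is enlarged. Given the two assignments on $B$, the difference $\Delta=Q(\xi)-Q(\xi')$ is an affine function of the other variables.

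\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Assume that $\eps\le1/2$ and that (b) fails for every set of size at most $\eps m$. Take $k$ large in terms of $\eps$, put $D=2k+9^kk^2$, and let $m$ be large in terms of $k$.

\step{Step 1: Most small sets have large collision probability.} Suppose that there are $N=\lceil k^{-3/2}m\rceil$ disjoint sets $B$ with $|B|\le2k$ and $\Col(B)\le5/k$. Apply Lemma~\ref{lem:resample} to them with $\varphi=k^{-7/8}$. Let $U$ be a union of between $1$ and $J$ of these sets. Condition on the two assignments on $U$, and consider the resulting difference $\Delta$.

If $\Delta$ involves at most $m/2$ variables, condition on those too. By Theorem~\ref{thm:KS}(i), the event $Q=\Delta=0$ has probability $O(m^{-1/2})\Pr[\Delta=0]$. Otherwise it has probability $O_\eps(m^{-3/4})$, by Theorem~\ref{thm:KS}(ii) with $s=\eps m/2$. Since $\Col(U)\le5/k$, the maximum in Lemma~\ref{lem:resample} is $O(k^{-1}m^{-1/2})$. Hence
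\[
\Pr[Q=0]=O\bigl(k^{-1/8}\sqrt{\log k}\bigr)\,m^{-1/2}<\eps/\sqrt m,
\]
a contradiction. Now delete a maximal disjoint family of such sets, which uses at most $\eps m/4$ variables. The set $V$ of remaining variables satisfies
\begin{equation}\label{eq:col}
\Col(B)>5/k\qquad\text{for all $B\subseteq V$ with $|B|\le2k$.}
\end{equation}

\step{Step 2: The rows are nearly proportional.} Let $A\in\RR^{V\times V}$ be the symmetric matrix with zero diagonal whose entries are the coefficients of the monomials $x_ix_j$. Call two rows \emph{separated} if they are linearly independent after deleting any $D$ columns. Suppose that $B$ indexes $k$ disjoint separated pairs.

The coefficient vector of $\Delta$ on $V\setminus B$ is the restriction of $\sum_{i\in B}(\xi_i-\xi_i')A_i$, which takes at most $9^k$ values. Let $W$ be the union of the supports of those values with at most $k^2$ nonzero entries. Then $|B\cup W|\le D$. By Theorem~\ref{thm:halasz}, the vector vanishes outside $B\cup W$ with probability at most $1/k$. If it does not, it has more than $k^2$ nonzero entries, and $\Pr[\Delta=0]\le\rho(k^2)\le1/k$. So $\Col(B)\le2/k$, contradicting \eqref{eq:col}.

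After deleting fewer than $2k$ further variables from $V$, and restricting $A$ accordingly, no two rows are separated.

\step{Step 3: Rank one plus bounded degree.} If every row has at most $D$ nonzero entries, then (a) holds. Otherwise let $a$ be a row with more than $D$ nonzero entries. Then $A=\lambda a^{\mathsf T}+E$ for a vector $\lambda$ and a matrix $E$ with at most $D$ nonzero entries in each row.

Join $i$ and $j$ when $\lambda_ia_j\ne\lambda_ja_i$. As $A$ is symmetric, each edge has $E_{ij}\ne0$ or $E_{ji}\ne0$. So any $t$ vertices span at most $Dt$ edges, and there is no $K_{2D+1,2D+1}$. On the indices with $(\lambda_i,a_i)\ne(0,0)$, this graph is complete multipartite, with parts given by proportionality. Hence all but at most $6D$ of these indices lie in one part. Deleting the others from $V$, we get
\[
A=\pm\ell\ell^{\mathsf T}+E
\]
for some vector $\ell$, and $E$ is now symmetric. If $\ell$ has at most $\eps m/2$ nonzero entries, deleting its support gives (a). We show that the other case is impossible.

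\step{Step 4: The two parts cannot both be large.} Let $F$ be the graph of the nonzero off-diagonal entries of $E$. Since (b) fails, $F$ has more than $\eps m/2$ non-isolated vertices. Its maximum degree is at most $D$. So we can greedily choose $i_1,\dots,i_k$ in the support of $\ell$ and non-isolated $j_1,\dots,j_k$, all at pairwise distance at least $3$ in $F$. Let $B$ consist of these $2k$ vertices, and let $h_t$ be a neighbour of $j_t$. Writing $y$ for the variables outside $B$, we have
\[
Q=\pm\frac12\Bigl(\sum_{i\in V}\ell_ix_i\Bigr)^2+\sum_{i\in B}x_ib_i(y)+c(y),
\]
where $b_i$ is affine and has coefficient $E_{ih}$ at each $h\in V\setminus B$.

If $\sum_{i\in B}(\xi_i-\xi_i')\ell_i\ne0$, then $\Delta$ involves at least $\eps m/2-O_k(1)$ variables, so it vanishes with probability $o(1)$. Therefore
\[
\Col(B)\le o(1)+\Pr\Bigl[\sum_{i\in B}(\xi_i-\xi_i')\,(\ell_i,b_i(y))=(0,0)\Bigr].
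\]
The determinant $\ell_{i_t}b_{j_t}(y)-\ell_{j_t}b_{i_t}(y)$ involves $y_{h_t}$, and involves no other $y_{h_{t'}}$. Given all coordinates of $y$ except $y_{h_1},\dots,y_{h_k}$, these $k$ determinants are independent, and each is nonzero with probability at least $1/2$. So at least $k/4$ are nonzero with probability at least $1-e^{-k/8}$. Theorem~\ref{thm:halasz} now gives $\Col(B)\le4/k+e^{-k/8}+o(1)$, contradicting \eqref{eq:col}.
\end{proof}

\section{The bounded-degree case}\label{sec:sparse}

\begin{proposition}\label{prop:sparse}
Fix $D$. As $m\to\infty$, every $m$-robust quadratic polynomial whose graph has maximum degree at most $D$ satisfies $\Pr[Q=0]\le(\sqrt{10/3}+o(1))\rho(m)$. Note that $\sqrt{10/3}<1.83$.
\end{proposition}
\begin{proof}
We may assume that $Q$ has a zero and involves all $n$ variables, so $n\ge m$. In this proof we use variables $y_i\in\{0,1\}$. Put $\Delta_i=Q|_{y_i=1}-Q|_{y_i=0}$ and $s=\sum_i\Pr[\Delta_i\ne0]$.

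\step{Step 1: Comparing $s$ with $m$.} If $i$ has at least three neighbours, then $\Pr[\Delta_i=0]\le\rho(3)=3/8$. Otherwise this probability is $0$, $1/4$ or $1/2$. Let $n_2$ be the number of indices for which it equals $1/2$. Then
\[
s\ge\tfrac58n-\tfrac18n_2\ge\tfrac35\bigl(n-\tfrac16n_2\bigr).
\]
The number of these $n_2$ indices with $\Delta_i=0$ has mean $n_2/2$ and variance $O_D(n)$. By Chebyshev's inequality, either $\Pr[Q=0]=O_D(n^{-0.8})$ and we are done, or this number is at least $n_2/2-n^{0.9}$ at some zero of $Q$. These vertices have degree at most $2$, so at least a third of them form an independent set. That set spans a subcube of zeros. Thus $m\le n-n_2/6+n^{0.9}$, and $s\ge(3/5-o(1))m$. It now suffices to prove
\begin{equation}\label{eq:sparse}
\Pr[Q=0]\le(1+o(1))\sqrt{4/(\pi s)}.
\end{equation}

\step{Step 2: Fourier setup.} Apply to the coefficients a $\mathbb Q$-linear map $\RR\to\mathbb Q$ that is nonzero on all nonzero values of $Q$ and of the $\Delta_i$. After rescaling, we may assume that the coefficients are integers. Then $\Pr[Q=0]\le\int_0^1|\chi(t)|\,dt$, where $\chi(t)=\EE e^{2\pi\mathrm itQ}$. Let $\|\cdot\|$ denote distance to $\ZZ$, and put
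\[
W_\theta(t)=\sum_i\EE\min(\|t\Delta_i\|,\theta)^2,\qquad W=W_{1/2}.
\]
The function $W_\theta/s$ is an average of functions $\min(\|th\|,\theta)^2$ with $h\in\ZZ\setminus\{0\}$. So Jensen's inequality gives, for $\lambda>0$,
\begin{equation}\label{eq:jensen}
\int_0^1e^{-\lambda W_\theta}\,dt\le\sqrt{\frac\pi{\lambda s}}+e^{-\lambda s\theta^2},\qquad\int_0^1e^{-\lambda W}\,dt\le\sqrt{\frac\pi{\lambda s}}.
\end{equation}

Partition the vertices into $D^2+1$ classes, each with pairwise distances at least $3$. For a class $I$, the functions $\Delta_i$ with $i\in I$ depend on disjoint sets of variables outside $I$. Hence $|\chi(t)|\le\prod_{i\in I}\EE|\cos(\pi t\Delta_i)|$. Since $|\cos\pi x|\le1-4\|x\|^2$, the best class gives $|\chi(t)|\le\exp(-4W(t)/(D^2+1))$.

Put $K=(D^2+1)\ln s$. The points with $W(t)>K$ contribute at most $s^{-4}$ to the integral. By \eqref{eq:jensen} with $\lambda=1/K$, the other points have measure $O(\sqrt{K/s})$.

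\step{Step 3: The main contribution.} Let $W(t)\le K$, and set $\gamma=s^{-1/5}$ and $\theta=s^{-2/5}$. Condition on the variables with $\EE\|t\Delta_i\|^2>\gamma^2$, of which there are at most $K/\gamma^2$. For every other $i$, all values of $\|t\Delta_i\|$ are at most $2^{D/2}\gamma$. Reducing coefficients modulo $1$, we find that $tQ$ is congruent to a constant plus a quadratic polynomial $R$ with coefficients $O_D(\gamma)$ and maximum degree at most $D$.

Write $\Delta_iR=R|_{y_i=1}-R|_{y_i=0}$. Parseval's identity gives $\Var R\ge\frac18\sum_i\EE(\Delta_iR)^2$. Also $|\Delta_iR|\ge\|t\Delta_i\|$. Discarding the conditioned vertices and their neighbours, we obtain
\[
\Var R\ge\tfrac18\bigl(W_\theta(t)-(D+1)K\gamma^{-2}\theta^2\bigr)=\tfrac18W_\theta(t)-o(1).
\]

We now use Stein's bound for dependency neighbourhoods~\cite[Section~3.2]{Ross}. For centred variables $X_j$ with neighbourhoods of bounded size and $\sigma^2=\Var\sum_jX_j$, it bounds the Wasserstein distance between $\sum_jX_j$ and $\mathcal N(0,\sigma^2)$ by
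\[
O\Bigl(\sigma^{-2}\sum_j\EE|X_j|^3+\sigma^{-1}\Bigl(\sum_j\EE X_j^4\Bigr)^{1/2}\Bigr).
\]
Apply this to the nonconstant monomials of $R$ written in $\pm1$ variables. Their squared coefficients sum to $\sigma^2$, so the distance is $O_D(\gamma)$. Consequently $|\EE e^{2\pi\mathrm iR}|\le e^{-2\pi^2\Var R}+O_D(\gamma)$, and
\[
|\chi(t)|\le(1+o(1))e^{-\pi^2W_\theta(t)/4}+O_D(\gamma).
\]
Integrating over $\{W\le K\}$ and using \eqref{eq:jensen} with $\lambda=\pi^2/4$ proves \eqref{eq:sparse}.
\end{proof}

\section{The structure of nearly extremal polynomials}\label{sec:structure}

\begin{proposition}\label{prop:structure}
Consider a sequence of $m$-robust quadratic polynomials $Q$ with $m\to\infty$ and $\Pr[Q=0]\ge1.9\rho(m)$. Along a subsequence, either each $Q$ is a product of two affine functions, or each $Q$ equals $\pm(\Lambda^2-w)$, where $\Lambda$ is affine and $w$ is a quadratic polynomial involving $o(m)$ variables.
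\end{proposition}
\begin{proof}
\textbf{Step 1: The quadratic part.} For fixed small $\eps$ and large $m$, alternative (a) of Theorem~\ref{thm:inverse} is impossible, by Proposition~\ref{prop:sparse} applied to each assignment on $X$. Letting $\eps\to0$ slowly, we find that $Q$ splits outside a set $X$ of size $o(m)$. Write $y$ for the variables in $X$ and $x$ for the others. Then
\[
Q=L(x)L'(x)+B_y(x)+c(y),
\]
where the coefficients of the linear form $B_y$ are affine in $y$.

Pass to a subsequence on which $L,L'$ have either $\Omega(m)$ or $o(m)$ disjoint bases. In the first case put $r=2$ and $\mathbf L=(L,L')$. In the second, enlarge $X$ by $o(m)$ variables so that the forms are dependent. We may then write their product as $\pm L^2$, and we put $r=1$ and $\mathbf L=(L)$. Here $L$ involves $\Omega(m)$ variables. Otherwise, along a subsequence, fixing $o(m)$ variables would make $Q$ affine and give $\Pr[Q=0]\le(1+o(1))\rho(m)$. So in both cases $\mathbf L$ has $\Omega(m)$ disjoint bases.

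\step{Step 2: The linear part, for most $y$.} Call $y$ \emph{flat} if $(\mathbf L,B_y)$ has fewer than $m^{0.9}$ disjoint bases. If $y$ is not flat, Theorem~\ref{thm:GK} gives $\Pr[Q=0\mid y]=o(m^{-1/2})$.

If $y$ is flat, then $B_y$ lies in the span of $\mathbf L$ outside a set $X_y$ of at most $3m^{0.9}$ variables. After fixing these too, $Q$ has the form $(L+\alpha)(L'+\beta)+\gamma$ or $\pm(L+\alpha)^2+\gamma$, with constants $\alpha,\beta,\gamma$. If $r=2$ and $\gamma\ne0$, Theorem~\ref{thm:GK} again gives probability $o(m^{-1/2})$. Otherwise the zero set is a union of at most two hyperplanes, each defined by an $(m-o(m))$-robust affine function. Thus
\begin{equation}\label{eq:fibre}
\Pr[Q=0\mid y]\le(2+o(1))\rho(m)\qquad\text{for every $y$,}
\end{equation}
and the proportion of flat $y$ is at least $0.95-o(1)$.

\step{Step 3: The linear part, for all $y$.} By averaging over the disjoint bases of $\mathbf L$, there is a basis $I_0$ such that a proportion at least $0.9$ of all $y$ are flat and have $X_y\cap I_0=\emptyset$. Call these $y$ \emph{good}. For $i\notin X\cup I_0$, let $\delta_i(y)$ be the determinant of the coefficients of $(\mathbf L,B_y)$ on $I_0\cup\{i\}$. It is affine in $y$, and it vanishes when $y$ is good and $i\notin X_y$.

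If $\delta_i$ is not identically zero, it is nonzero for at least half of all $y$. Then $i\in X_y$ for a set of good $y$ of proportion at least $0.4$. By double counting there are $O(m^{0.9})$ such indices. Move them into $X$. Now $B_y$ lies in the span of $\mathbf L$ for every $y$, with coefficients affine in $y$.

\step{Step 4: Concluding.} If $r=1$, completing the square gives the second alternative. If $r=2$, then $Q=(L+\alpha(y))(L'+\beta(y))+\gamma(y)$, with $\alpha,\beta$ affine and $\gamma$ quadratic. As in Step~2, the bound \eqref{eq:fibre} holds, and it improves to $o(m^{-1/2})$ when $\gamma(y)\ne0$. So $\Pr[\gamma=0]\ge0.95-o(1)$. A nonzero quadratic function on a cube vanishes with probability at most $3/4$. Hence $\gamma=0$, and $Q$ is a product.
\end{proof}

\section{Products of two affine functions}\label{sec:products}

\begin{proposition}\label{prop:product}
For large $m$, if $Q=\Lambda_1\Lambda_2$ is $m$-robust and $\Lambda_1,\Lambda_2$ are affine, then $\Pr[Q=0]\le\mu(m)$.
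\end{proposition}
\begin{proof}
Each factor is $m$-robust, so vanishes with probability at most $\rho(m)$. By \eqref{eq:murho}, we may assume that each vanishes with probability greater than $\rho'(m)$. Lemma~\ref{lem:linear}(ii) then lets us write $\Lambda_j=\sum_{i\in I_j}\pm x_i-t_j$, where $m\le|I_j|\le2m$, $|t_j|\le1$ and $t_j\equiv|I_j|\pmod2$. After changing the signs of variables,
\[
\Lambda_1=a+b+c_1-t_1,\qquad\Lambda_2=a-b+c_2-t_2.
\]
Here $a,b,c_1,c_2$ are the sums of the variables in four disjoint classes. The first two classes partition $I_1\cap I_2$, and the others are $I_1\setminus I_2$ and $I_2\setminus I_1$.

Suppose that $\Lambda_1=\Lambda_2=0$ has a solution on the cube with $a,b,c_1,c_2\in[-2,2]$. Fix at most two variables in each class to realise these sums, leaving an even number in each class. The contribution of the other variables to $(\Lambda_1,\Lambda_2)$ is distributed as $S-S'$, where $S,S'\in\ZZ^2$ are independent copies of a vector with variance $O(m)$. By Chebyshev's inequality and Cauchy--Schwarz, $\Pr[S=S']=\Omega(1/m)$. Therefore $\Pr[Q=0]\le2\rho(m)-\Omega(1/m)<\mu(m)$. It remains to see when such a \emph{small solution} exists.

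\step{Case 1: $I_1\ne I_2$.} By symmetry, assume that $I_2\setminus I_1\ne\emptyset$. Choose $a,b,c_1\in\{-1,0,1\}$ with the required parities and with sum $t_1$. Then $c_2=t_2-a+b$ has the required parity. If $|c_2|=3$, then $a=-b$, and negating both $a$ and $b$ makes $|c_2|=1$. So there is a small solution.

\step{Case 2: $I_1=I_2$.} Let $n'=|I_1|$. The equations give $a=(t_1+t_2)/2$ and $b=(t_1-t_2)/2$. This is a small solution unless both $a$ and $b$ have the wrong parity, so assume that they do.

If $n'$ is even, both classes have odd size and $Q=a^2-b^2$. This vanishes whenever $a,b\in\{\pm1\}$, and hence on a subcube of codimension $n'-2$. So $n'\ge m+2$. If $n'$ is odd, we may assume that the first class has odd size, by negating $\Lambda_2$ if necessary. Then $t_1=-t_2$, and $Q$ vanishes whenever $b=0$ and $a=\pm1$. So $n'\ge m+1$, and $\rho(n')=\rho(n'+1)$. In both cases $\Pr[Q=0]\le2\rho(n')\le2\rho(m+2)\le\mu(m)$.
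\end{proof}

\section{An Edwards-type inequality}\label{sec:edwards}

\begin{lemma}\label{lem:edwards}
Let $u$ be an integer-valued affine function on $\{-1,1\}^j$. Let $w=v^2$ be quadratic, where $v$ takes positive integer values. Suppose that $u+v\equiv N\pmod2$ and $|u|+v\le N$ everywhere, and that
\[
Q(x,z)=(x_1+\dots+x_N-u(z))^2-w(z)
\]
is $m$-robust. Then $\EE[u^2+w]\ge m-N+2$. If equality holds, then $w$ is the square of an affine function or $\Pr[Q=0]\le2\rho(m+2)$.
\end{lemma}
\begin{proof}
Suppose that $u$ and $v$ are constant on a subcube of codimension $c$ in $\{-1,1\}^j$. Fixing $x$ with sum $u+v$ shows that $m\le N+c$. If $v=1$, it suffices to fix $N-1$ coordinates of $x$ with sum $u$, so $m\le N+c-1$. Thus
\begin{equation}\label{eq:cert}
v^2+c\ge m-N+2,\qquad\text{with equality only if $v=1$.}
\end{equation}

\step{Step 1: The inequality.} Write $u=u_0+\sum_iu_iz_i$, so that $2u_i\in\ZZ$. Partition the indices into
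\[
H=\{i:u_i\notin\ZZ\},\qquad U=\{i:u_i\in\ZZ\setminus\{0\}\},\qquad R=\{i:u_i=0\}.
\]
Then $\EE u^2\ge|U|+|H|/4$. Flipping $z_i$ changes the parity of $v$ exactly when $i\in H$.

Call a pair in $R$ \emph{heavy} if its coefficient in $w$ has absolute value at least $2$. Take a maximal family of disjoint heavy pairs, say $k$ of them, and change signs so that their coefficients are positive. Call the other variables of $R$ \emph{spare}. A \emph{cell} is a subcube obtained by fixing $U$ arbitrarily and giving opposite values to the two variables of each chosen pair. Write $\EE_Cw$ for the mean of $w$ on a cell $C$. Its average over all cells is at most $\EE w-2k$.

Let $z$ minimise $w$ on $C$, and let $\bar z$ be its antipode in $C$. For a free variable $i$, let $\alpha_i\ge0$ be the change in $w$ on flipping $z_i$. Since $w$ is quadratic,
\[
\EE_Cw=w(z)+\tfrac14\sum_i\alpha_i+\tfrac14\bigl(w(\bar z)-w(z)\bigr).
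\]
Distinct positive squares differ by at least $3$, and by at least $8$ if they have the same parity. So $\alpha_i\ge3$ for $i\in H$, and each spare variable has $\alpha_i=0$ or $\alpha_i\ge8$. If $r$ spare variables have $\alpha_i\ne0$, then $\EE_Cw\ge v(z)^2+\frac34|H|+2r$.

Two spare variables with $\alpha_i=0$ are not adjacent in the graph of $w$. Otherwise flipping both would increase $w$ by at least $8$, and they would form another heavy pair. Hence $u$ and $v$ are constant on a subcube through $z$ of codimension $c=|U|+|H|+2k+r$. Averaging over cells and using \eqref{eq:cert}, we get
\[
\EE[u^2+w]\ge\operatorname*{avg}_C\,\bigl(v(z)^2+c+r\bigr)\ge m-N+2.
\]

From now on suppose that equality holds. Then $u_0=0$, $|u_i|=1$ for $i\in U$, and each chosen pair has coefficient exactly $2$. Moreover, for every cell and every minimiser $z$ in it,
\begin{equation}\label{eq:equality}
w(z)=w(\bar z)=1,\qquad r=0,\qquad\alpha_i=3\ \ (i\in H),\qquad|U|+|H|+2k=m-N+1.
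\end{equation}

\step{Step 2: Equality when $H=\emptyset$.} Here $w=1$ on every cell, and $v$ is odd everywhere. Fix the variables in $U$. For each chosen pair $e=\{i,i'\}$, put $a_e=(z_i+z_{i'})/2$ and $s_e=(z_i-z_{i'})/2$. One of these is $0$ and the other is $\pm1$. Since $w=1$ whenever all $a_e$ vanish,
\[
w=1+4\sum_ea_e(a_e+\pi_e)+\sum_{e<f}\gamma_{ef}a_ea_f,
\]
where $\pi_e$ is affine in the spare variables and the $s_f$ with $f\ne e$.

When only $a_e$ is nonzero, the values $5\pm4\pi_e$ are odd squares, so $|\pi_e|=1$. An affine function of independent signs with constant absolute value has only one term. Thus, up to sign, $\pi_e$ is $1$, some $s_f$, or a spare variable. In the first two cases, fix the other pairs with opposite values. Then $w=1$ for three of the four assignments on $e$, whatever the spare variables are. This gives a subcube of codimension $|U|+2k-1$ on which $u$ is constant and $v=1$, contradicting \eqref{eq:cert} and \eqref{eq:equality}. So each $\pi_e$ is a spare variable, up to sign.

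When exactly $a_e$ and $a_f$ are nonzero, the four values $9+4a_e\pi_e+4a_f\pi_f+\gamma_{ef}a_ea_f$ are odd squares with sum $36$. They are not all equal, so they are $1,1,9,25$. Values at opposite points differ by at most $16$, so $25$ is opposite $9$. This forces $\gamma_{ef}=8\pi_e\pi_f$. As $\gamma_{ef}$ is constant, all the $\pi_e$ are the same variable $\pi$, up to sign. Hence $w=(\pi+2\sum_e\pm a_e)^2$ if $k\ge1$, and $w=1$ if $k=0$.

So for every assignment on $U$, the variable $v$ is distributed as the absolute value of a sum of $2k+1$ signs. It is therefore independent of $x_1+\dots+x_N-u$, which is a sum of $N+|U|$ signs. By \eqref{eq:equality} there are $m+2$ signs in total, and $\Pr[Q=0]=2p_{m+2}(0)\le2\rho(m+2)$.

\step{Step 3: Equality when $H\ne\emptyset$.} Since $r=0$, flipping spare variables takes minimisers to minimisers. As $\bar z$ is a minimiser, so is the point obtained from $z$ by flipping all of $H$. Flipping a set $T\subseteq H$ in $z$ gives the value
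\[
1+3|T|+\sum_{\{i,i'\}\subseteq T}\beta_{ii'}
\]
for some constants $\beta_{ii'}$. This value is $1$ for $T=H$ and $4$ for $T=H\setminus\{i\}$, by \eqref{eq:equality}. Therefore
\begin{equation}\label{eq:row}
\sum_{i'\ne i}\beta_{ii'}=-6\qquad\text{for every $i\in H$.}
\end{equation}
Taking $|T|=2$ shows that $7+\beta_{ii'}$ is an odd square, so $\beta_{ii'}$ is $-6$, $2$, or at least $18$. Taking $|T|=3$ gives a value of at least $4$. So $\beta_{ii'}=\beta_{ii''}=-6$ implies $\beta_{i'i''}\ge18$.

Let $d$ be the maximum degree in the graph of pairs with $\beta_{ii'}=-6$. If $d\ge2$, then at a neighbour of a vertex of degree $d$, the sum in \eqref{eq:row} is at least $18(d-1)-6d>-6$. Thus $d\le1$, and \eqref{eq:row} forces $|H|=2$. It follows that on every cell, $w=1$ where $v$ is odd and $w=4$ where $v$ is even.

Suppose that $k\ge1$. Take a point of a cell with $w=4$, and vary one chosen pair. Its two opposite assignments both give $w=4$, and its coefficient is $2$. So its two equal assignments give positive even squares with sum $16$, which is impossible. Hence $k=0$, and the cells cover the cube. Writing $H=\{i,i'\}$, on each cell we have
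\[
w=\frac{5\pm3z_iz_{i'}}2=\Bigl(\frac{3z_i\pm z_{i'}}2\Bigr)^2.
\]
The sign is that of a coefficient of $w$, so it is the same on all cells. Thus $w$ is the square of an affine function.
\end{proof}

\section{Deduction of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each of the two examples has $m+1$ variables and a complete graph. So neither is constant on any subcube of codimension less than $m$. The first vanishes with probability $2\rho(m+1)=\mu(m)$. The factors of the second vanish with probabilities $\rho(m+1)=\rho(m)$ and $p_{m-1}(2)=\rho'(m)$. They never vanish together, since their difference is $3x_m+x_{m+1}$. So the second also attains $\mu(m)$.

Now suppose that there are $m$-robust quadratic polynomials with $\Pr[Q=0]>\mu(m)$ for arbitrarily large $m$. We pass to subsequences freely. By Propositions~\ref{prop:structure} and~\ref{prop:product}, we may assume that $Q=\Lambda^2-w$, where $w$ involves $j_1=o(m)$ variables and is not the square of an affine function. Since $Q$ has a zero, $w$ is not constant, so $j_1\ge1$.

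\step{Step 1: A normal form.} Let $n'$ variables occur in $\Lambda$ but not in $w$, so that $m\le n'+j_1$. Among these, take a largest class whose coefficients have equal absolute value, and let $N$ be its size. There are $b=\min(n'-N,\lfloor n'/2\rfloor)$ disjoint pairs with unequal absolute values.

Given the variables of $w$, the zeros of $Q$ lie on at most two hyperplanes. So Lemma~\ref{lem:linear}(i) gives $\Pr[Q=0]\le2\rho(n'+b)$. By \eqref{eq:murho}, this forces $n'+b\le m+1$. Hence $b\le j_1+1=o(m)$, and so $b=n'-N$. After rescaling and changing signs,
\[
Q=(x_1+\dots+x_N-u(z))^2-w(z),
\]
where $u$ is affine and $z$ consists of $j=j_1+b$ variables. We have
\begin{equation}\label{eq:sizes}
1\le j\le2j_1+1=o(m),\qquad m-j\le N\le m+1.
\end{equation}

\step{Step 2: The roots are nearly central.} Put $t_\pm=u\pm\sqrt w$. Call a root \emph{valid} if it is an integer congruent to $N$ modulo $2$. When $w=0$, declare $t_-$ invalid, to avoid counting a root twice. Let $\theta_\pm=\min(t_\pm^2,N)$ for valid roots, and $\theta_\pm=N$ otherwise. By \eqref{eq:binom},
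\[
\Pr[Q=0]=\sum_\pm\EE\bigl[p_N(t_\pm)\mathbf 1_{t_\pm\text{ valid}}\bigr]\le\rho(N)\sum_\pm\Bigl(1-\frac{\EE\theta_\pm-1}{8N}\Bigr).
\]
On the other hand, $\Pr[Q=0]>2\rho(N+j+2)\ge2\rho(N)(1-O(j/N))$. Therefore
\begin{equation}\label{eq:theta}
\EE[\theta_++\theta_-]=O(j).
\end{equation}

\step{Step 3: Descending to a smaller scale.} We claim that $j$ is bounded. Suppose that $j\to\infty$. By \eqref{eq:theta} and Markov's inequality, there is an absolute integer $C$ such that, with probability at least $0.99$, both roots are valid and satisfy $t_\pm^2\le Cj$. Choose $N'\in\{50Cj,50Cj+1\}$ with the parity of $N$. Note that $N'<N$. Put
\[
Q'=\Lambda_0^2-w,\qquad\Lambda_0=x_1+\dots+x_{N'}-u.
\]
This is obtained from $Q$ by fixing $N-N'$ variables with sum zero. So it is $m'$-robust, where $m'=m-N+N'$ lies between $N'-1$ and $N'+j$. By \eqref{eq:binom},
\[
\Pr[Q'=0]\ge2\cdot0.99^2\rho(N')\ge1.9\rho(m').
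\]
Thus Proposition~\ref{prop:structure} applies to $Q'$. We show that both of its conclusions are impossible.

First observe that the representation of $Q'$ is unique in the following sense. Suppose that $Q'=\pm(\Lambda_1^2-w_1)$, where $\Lambda_1$ is affine and $w_1$ omits three of $x_1,\dots,x_{N'}$. Comparing the coefficients of the three pairs shows that the sign is $+$. It also shows that all three variables have coefficient $1$ in $\Lambda_1$, after negating $\Lambda_1$ if necessary. Comparing all terms that contain one of these variables gives $\Lambda_1=\Lambda_0$. Hence $w_1=w$.

In the second conclusion of Proposition~\ref{prop:structure}, $w_1$ involves $o(m')=o(j)$ variables. So $w_1=w$ and $j_1=o(j)$, contradicting \eqref{eq:sizes}.

In the first conclusion, $Q'=\Gamma\Gamma'$ with $\Gamma,\Gamma'$ affine. Let $(\alpha_i,\beta_i)$ be the coefficients of $x_i$ in the two factors. Then $\alpha_i\beta_{i'}+\alpha_{i'}\beta_i=2$ for all distinct $i,i'\le N'$. If two of these vectors are linearly independent, they determine all the others, which are therefore equal. If all the vectors are proportional, then they are all equal. Either way, we can rescale the factors so that three of the vectors equal $(1,1)$. Now
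\[
Q'=\Bigl(\frac{\Gamma+\Gamma'}2\Bigr)^2-\Bigl(\frac{\Gamma-\Gamma'}2\Bigr)^2,
\]
and uniqueness shows that $w$ is the square of an affine function. This is again a contradiction.

\step{Step 4: Concluding.} We may now assume that $j$ is constant. By \eqref{eq:theta}, for every $z$ both roots are valid and bounded. So $u$ and $v=\sqrt w$ satisfy the hypotheses of Lemma~\ref{lem:edwards}. Since $t_+^2+t_-^2=2(u^2+w)$, the expansion \eqref{eq:stirling} gives
\[
\Pr[Q=0]=\sqrt{\frac8{\pi m}}\Bigl(1-\frac{N-m+\EE[u^2+w]+1/2}{2m}+O(m^{-2})\Bigr).
\]
Comparison with \eqref{eq:mu} yields $N-m+\EE[u^2+w]\le2+O(1/m)$. The left-hand side is a multiple of $2^{-j}$, so it is at most $2$ for large $m$. Hence equality holds in Lemma~\ref{lem:edwards}. As $w$ is not the square of an affine function, we conclude that $\Pr[Q=0]\le2\rho(m+2)\le\mu(m)$. This contradiction completes the proof.
\end{proof}

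\section{Concluding remarks}

\textbf{Small $m$.} Our proof does not give an explicit $m_0$, and we do not know whether Theorem~\ref{thm:main} holds for all $m\ge2$. It holds for $m=2$, since $\mu(2)=3/4$. It fails for $m=1$, as $(1+x_1)(1+x_2)$ shows.

\medskip\noindent\textbf{Higher degrees.} Theorem~\ref{thm:isolated} gives the exact answer in every degree when $m=n$. For general $n$, unions of $d$ hyperplanes cannot be extremal when $d$ is large. Sums of disjoint products of $d$ Boolean variables have point probabilities of order $2^{d/2}/\sqrt m$, an example that \cite{Gre} credits to \cite{MNV}. It would be interesting to find the first degree in which the asymptotic constant exceeds $d\sqrt{2/\pi}$.

\medskip\noindent\textbf{Inverse theory.} We use Lemma~\ref{lem:resample} only with bounded blocks. A version with growing blocks might give a power saving in Theorem~\ref{thm:inverse}. This would bear on the question in \cite{JKSW} about inverse theorems in which closeness is measured by the number of fixed variables.

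\end{document}
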